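# HK manifolds of Type $K3^{[m]}$ as moduli spaces of projective bundles on HK manifolds of Type $K3^{[n]}$, for arbitrary $m$ and $n$

Claude

*Autonomous unpublished manuscript*

**Abstract.** O'Grady realized hyperkähler (HK) manifolds of Type $K3^{[a^2+1]}$ as normalized moduli spaces of hyperholomorphic projective bundles on HK manifolds of Type $K3^{[2]}$, with the universal bundle inducing a rational Hodge isometry. We remove the restriction on the two dimensions, at the price of one class in the Picard group.

For all $m,n\ge 2$ we construct $20$-dimensional families of pairs $(X,W)$, of Types $K3^{[n]}$ and $K3^{[m]}$, in which $W$ is a connected component of the moduli space of stable projective bundles on $X$. The bundles are hyperholomorphic, and the universal bundle induces a Hodge isometry between hyperplanes of $H^2(X;\mathbb Q)$ and $H^2(W;\mathbb Q)$. Every $W$ of Picard number at least $5$, projective or not, occurs for every $n$. When $n-1$ is squarefree we determine exactly which $W$ of Picard number at least $3$ occur.

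## 1. Introduction

### 1.1. Main results

Let $X$ be a HK manifold, with symplectic form $\sigma_X$, Beauville–Bogomolov–Fujiki form $q_X$ and a Kähler class $\omega$. We write $M(X,\omega)$ for the analytic moduli space of $\omega$ slope stable bundles of projective spaces on $X$. It is the disjoint union of the spaces $M_{\overline{\mathbf w}}(X,\omega)$ of [OG1].

Let $W$ be a component of $M(X,\omega)$, and let $\mathscr P$ be the universal bundle on $X\times W$. Its discriminant $\Delta(\mathscr P)$ is the second Chern class of the adjoint bundle. Via $q_X$, the Künneth $(2,2)$-component of $\Delta(\mathscr P)$ defines the *Donaldson–Mukai map*
$$\lambda\colon H^2(X;\mathbb Q)\longrightarrow H^2(W;\mathbb Q).$$

**Definition 1.1.** A HK manifold $W$ is an *isometric moduli space* on $X$ if there are a Kähler class $\omega$ on $X$ and a subspace $T\subset H^2(X;\mathbb Q)$ with $\sigma_X,\omega\in T_{\mathbb C}$ such that the following hold.

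1. $W$ is isomorphic, as an analytic space, to a connected component of $M(X,\omega)$ whose points are hyperholomorphic projective bundles.
2. $\lambda|_T$ is a positive multiple of an isometric embedding of rational Hodge structures $T\to H^2(W;\mathbb Q)$, and $\lambda(\omega)$ is a Kähler class.

**Theorem 1.2.** *Let $m,n\ge2$, and let $t$ be an integer with $2(n-1)t\ge m+n$. Let $X$ be of Type $K3^{[n]}$. Let $\omega$ be a Kähler class on $X$ such that $\omega^\perp\cap \operatorname{NS}(X)=\mathbb Z\xi$, where*
$$\operatorname{div}(\xi)=1,\qquad q_X(\xi)=2(m-1)-2(n-1)t^2 .$$
*Then for every $r>m$ the space $M(X,\omega)$ has a connected component which is a HK manifold of Type $K3^{[m]}$ and parametrizes $\mathbb P^{R-1}$-bundles with $R=2(n-1)t\,r^n$. It is an isometric moduli space, with $T=\xi^\perp$.*

Next we start from the moduli space. Let $\widetilde\Lambda=U^{\oplus4}\oplus(-E_8)^{\oplus2}$ be the Mukai lattice, and let $W$ be of Type $K3^{[m]}$. By [Ma2, Sect. 9] there is an identification
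$$H^2(W;\mathbb Z)=w^\perp\subset\widetilde\Lambda,\qquad w \text{ primitive},\quad w^2=2m-2,$$
which is canonical up to isometries of $\widetilde\Lambda$. Let $\rho(W)$ be the Picard number of $W$.

**Theorem 1.3.** *Let $m,n\ge 2$ and let $W$ be of Type $K3^{[m]}$. Consider the following condition.*

$(*)$ *There is a primitive $v\in\widetilde\Lambda$, orthogonal to $\sigma_W$ and to a Kähler class, such that $v^2=2(n-1)c^2$ for an integer $c>0$.*

*Suppose that $(*)$ holds, and that either*

- (a) *$\rho(W)\ge3$, or*
- (b) *$n=2$, $m-1$ is not a square, and $\mathbb Zv+\mathbb Zw$ is anisotropic.*

*Then $W$ is an isometric moduli space on a HK manifold of Type $K3^{[n]}$.*

*Conversely, if $n-1$ is squarefree and $W$ is an isometric moduli space on a HK manifold of Type $K3^{[n]}$, then $(*)$ holds.*

**Corollary 1.4.** *Let $m,n\ge2$ be arbitrary. Every HK manifold of Type $K3^{[m]}$ with Picard number at least $5$ is an isometric moduli space on a HK manifold of Type $K3^{[n]}$. If $n-1$ is squarefree, for instance if $n=2$, Picard number at least $4$ suffices.*

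**Remark 1.5.** The first type not covered by [OG1] is $K3^{[3]}$. Let $W$ be of this type with $\operatorname{NS}(W)=\mathbb Z\eta$, where $\operatorname{div}(\eta)=1$ and $q_W(\eta)=-2d$ for an odd prime $d$. Then $\eta$ is not a wall divisor, and $(*)$ for $n=2$ says that $2x^2-dy^2=1$ has a rational solution. So $W$ is an isometric moduli space on a fourfold of Type $K3^{[2]}$ if and only if $d\equiv\pm1\pmod 8$.

**Remark 1.6.** Some hypothesis on the Picard group is needed. If $\rho(W)=0$, Definition 1.1 forces $T=H^2(X;\mathbb Q)$, and then $(m-1)(n-1)$ is a square, as in [OG1, Rmk. 1.4]. We do not know whether a very general $W$ can be a moduli space whose Donaldson–Mukai map is *not* a multiple of an isometry. We also do not settle the cases with $\rho(W)\le2$ in general.

### 1.2. Background and motivation

Theorems 1.1 and 1.3 of [OG1] concern the pairs $(n,m)=(2,a^2+1)$. They produce an irreducible component whose normalization is bimeromorphic to a HK manifold of Type $K3^{[a^2+1]}$. The normalization is itself HK when $X$ is suitably polarized or has Picard number zero. In the notation of $(*)$, this is the case $n=2$, $v=w$.

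Bignami, Buelli, Macías Tarrío, Vacca and Zuliani [B+] obtained smooth components with $m=n$, starting from Markman's bundles [Ma3]. Bottini [Bo] obtained components of Type OG10 on fourfolds.

Theorems 1.2 and 1.3 are the counterparts of O'Grady's two theorems for all pairs $(n,m)$. Our construction has $v\neq\pm w$. It requires neither a normalization nor a bimeromorphic modification. The general member of each of our families is not projective.

### 1.3. Outline of the proofs

Let $\mathscr E$ be a spherical bundle on a $K3$ surface $S$, and let $F$ vary in a moduli space $\mathscr M$ of dimension $2m$. In [OG1, OG2] a bundle on $S^{[2]}$ is obtained from $\mathscr E\boxtimes F\oplus F\boxtimes\mathscr E$. There $\mathscr E$ and $F$ have the same $c_1/\operatorname{rk}$ and orthogonal Mukai vectors, which forces $m=a^2+1$.

We only ask that $\mathscr E$ and $F$ have the same slope for one polarization. We then correct the induced bundle on $S^n$ by $\operatorname{RHom}(\mathscr E,F)\otimes\mathscr E^{\boxtimes n}$. For $\mathscr E=\mathscr O_S$ the resulting functor is, up to a shift, the one defined by the universal ideal sheaf. That functor was studied by Addington [Ad] and Markman–Mehrotra [MM]; see [RZ] for stability results in this circle of ideas.

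We obtain a bundle on $S^{[n]}\times\mathscr M$. Its discriminant is invariant under the orthogonal group of a hyperplane $T$ of $H^2$, and it is stable for a Kähler class *lying in $T$*. We deform it along the twistor lines contained in $T$, following the method of Verbitsky and Markman [Ve1, Ma3].

To reach a prescribed $W$, we must choose Mukai vectors for which the sheaves on $S$ are locally free and have controlled Jordan–Hölder factors. This is an arithmetic problem.

### 1.4. Organization of the paper

Section 2 solves the arithmetic problem and produces $S$, $\mathscr E$ and $\mathscr M$. Section 3 studies the bundles on $S^{[n]}$. Section 4 contains the deformation argument and the proofs of the main results.

### 1.5. Notation

The Mukai vector of a sheaf or complex is $v(\cdot)=\operatorname{ch}(\cdot)\sqrt{\operatorname{Td}}$. The Mukai pairing on $\widetilde H(S)$ is
$$\langle(r,l,z),(r',l',z')\rangle=l\cdot l'-rz'-r'z.$$
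We write $H^2(S^{[n]})=\boldsymbol\mu(H^2(S))\oplus\mathbb Z\delta$, where $q(\delta)=-2(n-1)$. A *root* is a vector of square $-2$.

## 2. Admissible triples of Mukai vectors

### 2.1. Set up

Let $w,s,p\in\widetilde\Lambda$ be linearly independent primitive vectors such that
$$w^2=2m-2,\qquad s^2=-2,\qquad p^2=0,\qquad\langle w,p\rangle>0,\qquad\langle s,p\rangle>0 .$$
Let $L$ be the saturation of their span. We call $u\in L$ *positive* if $u=p$, or if $u^2\ge-2$ and $\langle u,p\rangle>0$.

**Definition 2.1.** The triple $(w,s,p)$ is *admissible* if $L$ has signature $(1,2)$ and the following hold.

- (A1) No root of $L$ is orthogonal to $p$.
- (A2) $s$ is not a sum of two or more positive classes.
- (A3) Whenever $w$ is a sum of positive classes, all summands but one are equal to $s$.

Given an admissible triple and $n\ge2$, we set
$$v_0:=s+\frac{n}{\langle s,p\rangle}\,p,\qquad T:=\{w,v_0\}^\perp\subset\widetilde\Lambda_{\mathbb Q}.\tag{2.1}$$
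Then $v_0^2=2n-2$, and $T$ has signature $(3,19)$.

A nondegenerate even lattice of rank at most $3$ has a primitive embedding in $\widetilde\Lambda$, unique up to isometries of $\widetilde\Lambda$ [Ni, Thm. 1.14.4]. We may therefore construct $L$ abstractly. Moreover, a primitive embedding of a nondegenerate primitive sublattice of $L$ extends to a primitive embedding of $L$.

### 2.2. Existence of admissible triples, I

**Proposition 2.2.** *Let $N_0\subset\widetilde\Lambda$ be a primitive sublattice of signature $(1,b)$ with $b\ge2$. Suppose that $N_0$ contains primitive vectors $w,v$ with $w^2=2m-2$ and $v^2=2(n-1)c^2$. Then there is an admissible triple $(w,s,p)$ with $v_0\in N_0\otimes\mathbb Q$.*

*Proof.* **Step 1: an auxiliary lattice.** The lattice $w^\perp\cap N_0$ is definite. Hence only finitely many primitive rank-$2$ sublattices of $N_0$ containing $w$ have discriminant below a given bound. By Borel density, the orbit $O(N_0)v$ is Zariski dense in the quadric containing it.

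So, after moving $v$ in its orbit, we may assume that $\langle v,w\rangle>0$ and that the saturation $N$ of $\mathbb Zv+\mathbb Zw$ has rank $2$ and discriminant $-d$, with $d$ as large as we wish compared to $c,m,n$. Put
$$j:=[N:\mathbb Zv+\mathbb Zw],\qquad k:=\langle v,w\rangle/c.$$
From $j^2d=\langle v,w\rangle^2-v^2w^2$ we get $k\ge j\sqrt d/c$.

Since $v$ is primitive, there is $f\in N^\vee$ with $f(v)=c(n-2)$. The value $f(w)$ can be changed by any multiple of $j$, so we may arrange that $e:=f(w)$ lies in $[k/3,2k/3]$. Put $e':=k-e$. As $d$ is large,
$$e>w^2,\qquad 2ee'>nw^2.\tag{2.2}$$

Let $L_0$ be the group $N\oplus\mathbb Zs$, with the form that extends the form of $N$ by $s^2=-2$ and $\langle s,\cdot\rangle|_N=f$. The vector $p_0:=v/c-s$ satisfies
$$p_0^2=0,\qquad\langle p_0,s\rangle=n,\qquad\langle p_0,w\rangle=e'.$$
The vector $y:=nw-e's$ is orthogonal to $p_0$, and by (2.2)
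$$y^2=n^2w^2-2nee'-2e'^2<-2e'^2 .$$
Thus $L_0$ has signature $(1,2)$.

The Gram determinant of $w,s,p_0$ is $-y^2$, and $w,s,cp_0$ span a sublattice of index $j$ in $L_0$. Therefore
$$|\operatorname{disc}L_0|=c^2|y^2|/j^2\ge 2d/9.$$
Let $p'$ be the primitive vector of $L_0$ on the ray of $p_0$. Its divisibility in $L_0$ is at most $\langle p',s\rangle\le cn$. A generator of $p'^\perp/p'$ has square $-|\operatorname{disc}L_0|/\operatorname{div}(p')^2$, which is less than $-2$. Hence no root of $L_0$ is orthogonal to $p_0$.

**Step 2: passing to a sparse sublattice.** Let $\ell$ be a prime. Set
$$L_a:=\mathbb Zw+\mathbb Zs+\ell^aL_0,$$
and let $p$ be the primitive vector of $L_a$ on the ray of $p_0$. We claim that for $a\gg0$ the triple $(w,s,p)$ satisfies (A1)–(A3) in $L_a$. Condition (A1) follows from Step 1.

Choose coordinates $u=(r,l,z)$ on $L_0\otimes\mathbb Q$ such that $p_0=(0,0,-1)$ and $u^2=l^2-2rz$, where $l$ lies in a negative definite line. Consider a decomposition of $w$ or $s$ into positive classes of some $L_a$.

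The first coordinates of elements of $L_0$ lie in a discrete subgroup of $\mathbb Q$. So the number of summands with $r>0$ is bounded, and so are their first coordinates. These summands satisfy $z\le(l^2+2)/2r$. The remaining summands have $l=0$ and $z<0$. Since the sum of the last coordinates is fixed, all coordinates of all summands are bounded independently of $a$.

Now $\bigcap_aL_a=\mathbb Zw+\mathbb Zs$. Hence for $a\gg0$ every summand lies in $\mathbb Zw+\mathbb Zs$, and in particular none equals $p$.

Let $u=\alpha w+\beta s$ be a summand with $\beta\ne0$. We have
$$w^2u^2=\langle u,w\rangle^2-\beta^2(e^2+2w^2),$$
so $u^2\ge-2$ gives $|\langle u,w\rangle|\ge|\beta|e$. Moreover
$$w^2\langle u,p_0\rangle=e'\langle u,w\rangle+\beta(nw^2-ee'),$$
and $|nw^2-ee'|<ee'$ by (2.2). So $\langle u,w\rangle$ has the sign of $\langle u,p_0\rangle$, and therefore $\langle u,w\rangle\ge e$.

Summands with $\beta=0$ are positive multiples of $w$. Pair the decomposition with $w$, and use $\langle s,w\rangle=e>w^2$. It follows that there is only one summand. This proves the claim.

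**Step 3: embedding.** It remains to find a prime $\ell$ and, for arbitrarily large $a$, a primitive embedding of $\mathbb Zw+\ell^aN$ in $N_0$ which fixes $w$. Indeed, such an embedding extends to a primitive embedding $L_a\subset\widetilde\Lambda$. The vector $v_0=s+p_0=v/c$ is then sent to $N_0\otimes\mathbb Q$.

Let $\eta$ generate $w^\perp\cap N$. Choose a rational plane $E\subset w^\perp\cap(N_0\otimes\mathbb Q)$ containing $\eta$. The group $SO(E)$ is the group of norm one elements of an imaginary quadratic field $K$. We let it act trivially on $E^\perp$.

Let $\ell$ be an odd prime which splits in $K$ and divides none of $w^2$, $\eta^2$, $\operatorname{disc}(E\cap N_0)$. Let $\pi$ generate a positive power of a prime ideal over $\ell$, and put $\gamma:=\pi/\bar\pi\in SO(E)$. Since $\gamma$ is a unit away from $\ell$, after replacing it by a power we may assume that it preserves $N_0[1/\ell]$.

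Over $\mathbb Z_\ell$ the lattice $E\cap N_0$ is a hyperbolic plane, and $\eta$ has unit coordinates in an isotropic basis. So the denominator of $\gamma^i\eta$ is $\ell^a$, where $a\to\infty$ as $i\to\infty$. Checking prime by prime, we find
$$N_0\cap\gamma^i(N\otimes\mathbb Q)=\gamma^i(\mathbb Zw+\ell^aN).$$
Thus $\gamma^i$ is the required embedding. $\square$

### 2.3. Existence of admissible triples, II

**Proposition 2.3.** *Let $n=2$, and suppose that $m-1$ is not a square. Let $N\subset\widetilde\Lambda$ be a primitive anisotropic sublattice of signature $(1,1)$. Suppose that $N$ contains a primitive $w$ with $w^2=2m-2$ and a vector $v$ with $v^2=2c^2>0$, and that*
$$\{u\in N\setminus\{0\}\mid u^2\ge-2,\quad 0\le\langle u,w\rangle\le w^2/2\}=\emptyset.\tag{2.3}$$
*Then there is an admissible triple $(w,s,p)$ with $v_0\in N\otimes\mathbb Q$.*

*Proof.* Let $L$ be the orthogonal sum $N\oplus\mathbb Zs$, where $s^2=-2$. It contains the isotropic vector $v+cs$. Choose an isotropic $p\in L$ for which $\langle p,w\rangle$ is positive and minimal.

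If a root were orthogonal to $p$, then $L_{\mathbb Q}\cong U_{\mathbb Q}\oplus\langle-2\rangle$, and $N$ would be isotropic by Witt cancellation. This gives (A1). After reflecting in $s$ we may assume that $\langle p,s\rangle>0$. The vectors $w,s,p$ are independent because $m-1$ is not a square. Since $n=2$, the vector $v_0$ is orthogonal to $s$, so it lies in $N\otimes\mathbb Q$.

We claim that $\langle u,w\rangle>0$ for every positive class $u\neq s$. This is clear if $u^2\ge0$, so let $u$ be a root.

- If $\langle u,w\rangle<0$, the reflection of $p$ in $u$ contradicts the minimality of $\langle p,w\rangle$.
- If $\langle u,w\rangle=0$, write $u=u'+is$ with $u'\in N$. Then $u'^2\ge-2$, so $u'=0$ by (2.3), and $u=s$.

Condition (A2) follows from the claim by pairing with $w$. Suppose that (A3) fails. Then some summand $u$ satisfies $0<\langle u,w\rangle\le w^2/2$, and its projection to $N$ violates (2.3). $\square$

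### 2.4. The associated moduli space of sheaves

**Proposition 2.4.** *Let $(w,s,p)$ be admissible. There are a polarized $K3$ surface $(S,h)$ of Picard number $2$, an identification $\widetilde\Lambda=\widetilde H(S;\mathbb Z)$ with $p=(0,0,-1)$, and a $w$-generic polarization $h'$ such that the following hold.*

1. *There is an $h$ slope stable vector bundle $\mathscr E$ with $v(\mathscr E)=s$.*
2. *The moduli space $\mathscr M:=\mathscr M_w(S,h')$ is a HK variety of Type $K3^{[m]}$, and there is a universal sheaf $\mathscr F$ on $S\times\mathscr M$.*
3. *Every $[F]\in\mathscr M$ satisfies $\operatorname{Hom}(F,\mathscr E)=0$ and fits into an exact sequence*
$$0\to\mathscr E^{\oplus k}\to F\to\mathscr H\to0,\qquad k\ge0,\tag{2.4}$$
*where $\mathscr H\not\cong\mathscr E$ is an $h$ slope stable vector bundle with the same $h$ slope as $\mathscr E$.*

*Proof.* Write $\widetilde\Lambda=\mathbb Z\oplus\Lambda_{K3}\oplus\mathbb Z$ with
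$$p=(0,0,-1),\qquad s=(r,l_s,z_s),\qquad w=(r_w,l_w,z_w).$$
We may change this decomposition by $\exp(\beta)$ for any $\beta\in\Lambda_{K3}$. Since $w$ is primitive, a suitable class of $\beta$ modulo $r_w$ gives $\gcd(r_w,z_w)=1$. Within that class we can also achieve $l_s^2>0$.

The class $l':=rl_w-r_wl_s$ has negative square, because $L$ has signature $(1,2)$. So $l_s$ and $l'$ span a hyperbolic plane. Let $S$ be a $K3$ surface whose Néron–Severi group is the saturation of this plane, and let $h$ generate $l'^\perp\cap \operatorname{NS}(S)$.

By (A1), no root of $\operatorname{NS}(S)$ is orthogonal to $h$. After changing the marking we may therefore assume that $h$ is ample. The algebraic Mukai vectors of positive rank with the same $h$ slope as $s$ are exactly those of positive rank in $L$.

Choose $h'$ close to $h$ and generic for $s$ and $w$, such that $s$ has smaller $h'$ slope than $w$. This is possible because $l'\ne0$. By [Yo, Thm. 8.1] there is an $h'$ stable sheaf $\mathscr E$ with Mukai vector $s$, and $\mathscr M$ is of Type $K3^{[m]}$. A universal sheaf exists because $\gcd(r_w,z_w)=1$. Comparing $h'$ slopes gives $\operatorname{Hom}(F,\mathscr E)=0$.

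Since $h'$ is close to $h$, the sheaves $\mathscr E$ and $F$ are $h$ slope semistable. Let $G$ be a Jordan–Hölder factor of one of them for the $h$ slope. Then
$$v(G)=v(G^{\vee\vee})+\operatorname{length}(G^{\vee\vee}/G)\,p,$$
and $v(G^{\vee\vee})$ is a positive class.

By (A2), $\mathscr E$ is locally free and $h$ slope stable. It is the only such bundle with Mukai vector $s$, because $s^2=-2$. By (A3) and the independence of $w,s,p$, all Jordan–Hölder factors of $F$ are locally free, and all but one are isomorphic to $\mathscr E$. The remaining factor $\mathscr H$ is the last quotient, because $\operatorname{Hom}(F,\mathscr E)=0$. Since $\operatorname{Ext}^1(\mathscr E,\mathscr E)=0$, we obtain (2.4). $\square$

## 3. A family of slope stable vector bundles on $S^{[n]}$

### 3.1. Main result

Throughout the section $S,h,\mathscr E,\mathscr M,\mathscr F$ are as in Proposition 2.4, and $T$ is as in (2.1). We put
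$$r:=\langle s,p\rangle=\operatorname{rk}\mathscr E,\qquad\nu:=\langle w,p\rangle/r,\qquad e:=\langle w,s\rangle .$$

Recall the Looijenga–Lunts–Verbitsky (LLV) algebra of a HK manifold $Y$. It is $\mathfrak{so}(\widetilde H(Y))$, where $\widetilde H(Y)=\mathbb Q\oplus H^2(Y;\mathbb Q)\oplus\mathbb Q$, and it acts on $H^*(Y;\mathbb Q)$. Its subalgebra $\mathfrak{so}(H^2(Y;\mathbb Q))$ acts by derivations.

**Proposition 3.1.** *There are a vector bundle $\mathbb V$ of rank $r^n(n\nu+e)$ on $S^{[n]}\times\mathscr M$, Hodge isometric embeddings of $T$ in $H^2(S^{[n]};\mathbb Q)$ and in $H^2(\mathscr M;\mathbb Q)$, and a class $\omega_0\in T_{\mathbb R}$, with the following properties. We write $\mathbb V_y$ for the restriction of $\mathbb V$ to $S^{[n]}\times\{y\}$.*

1. *$\operatorname{Hom}(\mathbb V_y,\mathbb V_{y'})$ is $\mathbb C$ if $y=y'$ and zero otherwise, and $\dim\operatorname{Ext}^1(\mathbb V_y,\mathbb V_y)=2m$.*
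2. *$\Delta(\mathbb V)$ is annihilated by the diagonal action of $\mathfrak{so}(T)$. The Donaldson–Mukai map restricts to a positive multiple of the identity of $T$.*
3. *$\omega_0$ is a Kähler class on both factors, and no nonzero vector of $T$ is orthogonal to both $\omega_0$ and the symplectic form.*
4. *$\mathbb V$ is slope stable for the Kähler class $(\omega_0,\tau\omega_0)$ if $\tau\gg0$.*

The proof occupies the rest of the section.

### 3.2. The construction

Let $Y$ be the isospectral Hilbert scheme, with its projections $a\colon Y\to S^n$ and $b\colon Y\to S^{[n]}$. The map $b$ is finite and flat. The functor
$$V\mapsto V^\flat:=(b_*La^*V)^{\mathfrak S_n}$$
is an equivalence $D^b_{\mathfrak S_n}(S^n)\to D^b(S^{[n]})$, by the theorem of Bridgeland–King–Reid and Haiman in the form given in [Kr]. It takes vector bundles to vector bundles of the same rank. Set
$$\mathscr A:=\mathscr E^{\boxtimes n},\qquad\mathscr G(F):=\operatorname{Ind}_{\mathfrak S_{n-1}}^{\mathfrak S_n}\big(F\boxtimes\mathscr E^{\boxtimes(n-1)}\big).$$
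Then $\mathscr G(\mathscr E)=\mathscr A\oplus\mathscr B$, where $\mathscr B$ is $\mathscr A$ tensored with the standard $(n-1)$-dimensional representation. The inclusion $\mathscr A\subset\mathscr G(\mathscr E)$ and the evaluation map define an exact triangle
$$\operatorname{RHom}(\mathscr E,F)\otimes\mathscr A\longrightarrow\mathscr G(F)\longrightarrow\Phi(F).\tag{3.1}$$

Let $[F]\in\mathscr M$, and let $k$ be as in (2.4). The spaces $\operatorname{Ext}^i(\mathscr E,F)$ have dimensions $k$, $k+e$, $0$ for $i=0,1,2$. Hence $\Phi(F)$ is an equivariant vector bundle, and it has a filtration with successive quotients
$$\mathscr B^{\oplus k},\qquad\mathscr G(\mathscr H),\qquad\mathscr A^{\oplus(k+e)}.\tag{3.2}$$

Perform the same construction over $\mathscr M$, starting from $\mathscr F$. The result is a complex on $S^{[n]}\times\mathscr M$ whose derived restrictions to the fibers are the vector bundles $\Phi(F)^\flat$. It is therefore a vector bundle, and we call it $\mathbb V$. Its rank is $r^n(n\nu+e)$.

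### 3.3. Cohomology computations

The following lemma gives Item (1) of Proposition 3.1. For $\mathscr E=\mathscr O_S$ it follows from [Ad, MM].

**Lemma 3.2.** *Let $[F],[F']\in\mathscr M$. Then*
$$\operatorname{Ext}^i(\Phi F,\Phi F')\cong\operatorname{Ext}^i(F,F')\qquad\text{for } i\le1.$$
*Moreover $\operatorname{Hom}(\mathscr A,\Phi F)=\operatorname{Hom}(\Phi F,\mathscr B)=0$.*

*Proof.* All Ext groups on $S^n$ are equivariant. Let
$$A_j:=\operatorname{Sym}^j\operatorname{Ext}^*(\mathscr E,\mathscr E)=\mathbb C[\zeta]/(\zeta^{j+1}),\qquad \deg\zeta=2.$$
The space $K:=\operatorname{Ext}^*(F,\mathscr E)$ lies in degrees $1,2$, and $K':=\operatorname{Ext}^*(\mathscr E,F')$ lies in degrees $0,1$. The Künneth formula gives
$$\operatorname{Ext}^*(\mathscr A,\mathscr A)=A_n,\qquad\operatorname{Ext}^*(\mathscr A,\mathscr GF')=K'\otimes A_{n-1},\qquad\operatorname{Ext}^*(\mathscr GF,\mathscr A)=K\otimes A_{n-1},$$
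$$\operatorname{Ext}^*(\mathscr GF,\mathscr GF')=\big(\operatorname{Ext}^*(F,F')\otimes A_{n-1}\big)\oplus\big(K\otimes K'\otimes A_{n-2}\big).$$

For degree reasons, $\operatorname{Ext}^2(\mathscr E,\mathscr E)$ acts as zero on $K'$. So the maps
$$K'\otimes A_n\to K'\otimes A_{n-1},\qquad K\otimes K'\otimes A_{n-1}\to K\otimes K'\otimes A_{n-2}$$
induced by (3.1) for $F'$ are the natural surjections. Their kernels lie in degrees $\ge2n$ and $\ge2n-1$ respectively. It follows that
$$\operatorname{Ext}^i(\mathscr A,\Phi F')=0\quad (i\le2),\qquad\operatorname{Ext}^i(\mathscr GF,\Phi F')=\operatorname{Ext}^i(F,F')\quad(i\le1).$$

Now apply $\operatorname{RHom}(-,\Phi F')$ to (3.1) for $F$. The complex $\operatorname{RHom}(\mathscr E,F)^\vee\otimes\operatorname{RHom}(\mathscr A,\Phi F')$ has cohomology in degrees $\ge2$, so the first assertion follows.

Finally, use the exact sequence $\mathscr GF\to\Phi F\to\mathscr A^{\oplus(k+e)}\to0$. Since $\operatorname{Hom}(F,\mathscr E)=0$ and $\operatorname{Hom}(\mathscr A,\mathscr B)=0$, we get $\operatorname{Hom}(\Phi F,\mathscr B)=0$. $\square$

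### 3.4. Characteristic classes

Let $\mathsf a\in H^*(S^{[n]};\mathbb Q)$ be the Mukai vector of $\mathscr A^\flat$. Let
$$\mathsf g\colon\widetilde H(S;\mathbb Q)\to H^*(S^{[n]};\mathbb Q)$$
be the map on Mukai vectors induced by the integral functor $F\mapsto\mathscr G(F)^\flat$. Let $\mathsf a_0,\mathsf g_0$ be the same objects with $\mathscr O_S$ in place of $\mathscr E$. By [Kr], they correspond to $\mathscr O_{S^{[n]}}$ and to the tautological functor $F\mapsto F^{[n]}$.

Let $g$ be the isometry of $\widetilde H(S;\mathbb Q)$ given by $\exp(-c_1(\mathscr E)/r)$ followed by $(u_0,u_2,u_4)\mapsto(u_0/r,\,u_2,\,ru_4)$. Then
$$g(s)=(1,0,1),\qquad g(v_0)=(1,0,1-n),\qquad g(w)=(\nu,\,l,\,-\nu-e),\tag{3.3}$$
where $0\ne l\in\operatorname{NS}(S)_{\mathbb Q}$ and $l\cdot h=0$. Let $D$ be the operator which multiplies $H^{2j}(S^{[n]})$ by $r^{n-j}$.

**Lemma 3.3.** *There is $b_0\in H^2(S^{[n]};\mathbb Q)$ such that*
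$$\mathsf a=\exp(b_0)\,D(\mathsf a_0),\qquad\mathsf g(u)=\exp(b_0)\,D\big(\mathsf g_0(gu)\big).$$

*Proof.* An autoequivalence $\Psi$ of $D^b(S)$ induces an autoequivalence $\Psi^{\boxtimes n}$ of $D^b_{\mathfrak S_n}(S^n)$, and hence an autoequivalence $\Psi^{[n]}$ of $D^b(S^{[n]})$.

Let $\jmath\colon\mathfrak{so}(\widetilde H(S))\to\mathfrak{so}(\widetilde H(S^{[n]}))$ be the embedding induced by $\boldsymbol\mu$, conjugated by $\exp(-\delta/2)$. By [Ta, Thm. A] and [Be, Thm. 7.4], the following holds on cohomology:
$$\Psi^{[n]}\,\jmath(x)\,(\Psi^{[n]})^{-1}=\jmath(\Psi x\Psi^{-1}).\tag{3.4}$$

Define $\mathsf a$ and $\mathsf g$ with an arbitrary object of $D^b(S)$ in place of $\mathscr E$. They depend polynomially on its Mukai vector, because external powers are polynomial operations in equivariant topological $K$-theory. These polynomial maps are equivariant for every pair $(\Psi,\Psi^{[n]})$.

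Apply this to tensor products by powers of line bundles, and to their conjugates by the spherical twist in $\mathscr O_S$. By (3.4), these act as $(\exp ix,\ \exp i\jmath(x))$ with $i\in\mathbb Z$ and $x$ nilpotent. The elements $x$ so obtained span two opposite nilradicals of
$$\mathfrak{so}(\mathbb Q\oplus\operatorname{NS}(S)_{\mathbb Q}\oplus\mathbb Q),$$
so they generate this Lie algebra. The two polynomial maps are therefore equivariant for the whole Lie algebra.

The embedding $\jmath$ sends multiplication by $\beta\in H^2(S)$ to multiplication by $\boldsymbol\mu(\beta)$. It sends the grading operator of $S$ to the grading operator of $S^{[n]}$, conjugated by $\exp(-\delta/2)$. Hence $g^{-1}$ acts on $H^*(S^{[n]})$ as $\exp(b_0)D$ for some $b_0$. Since $s=g^{-1}(v(\mathscr O_S))$, the lemma follows. $\square$

Let
$$\phi_0(u):=\mathsf g_0(u)+\langle(1,0,1),u\rangle\,\mathsf a_0.$$
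Then $-\phi_0$ is the map induced by the universal ideal sheaf on $S\times S^{[n]}$. The components of $\phi_0(u_0,u_2,u_4)$ in degrees $0$ and $2$ are
$$(n-1)u_0-u_4,\qquad\boldsymbol\mu(u_2)-u_0\delta.\tag{3.5}$$
By (3.1) and Lemma 3.3,
$$v(\mathbb V)=\big((\exp(b_0)\,D\,\phi_0\, g)\otimes\operatorname{Id}\big)\,v(\mathscr F).\tag{3.6}$$

We embed $T$ in $H^2(S^{[n]};\mathbb Q)$ by sending $u$ to the degree $2$ component of $\phi_0(gu)$. By (3.3) and (3.5), this is a Hodge isometric embedding, with image
$$\{\boldsymbol\mu(\beta)-y\delta\mid\beta\cdot l=y\,((n-2)\nu-e)\}.\tag{3.7}$$
We embed $T$ in $H^2(\mathscr M;\mathbb Q)$ by the Mukai isometry $w^\perp\cong H^2(\mathscr M)$, up to a sign which will be fixed in Subsection 3.6.

**Lemma 3.4.** *The class $\Delta(\mathbb V)$ is annihilated by the diagonal action of $\mathfrak{so}(T)$.*

*Proof.* We use Markman's theorem [Ma1, Thm. 1.6]. Let $\mathscr U$ be a universal sheaf on $S\times\mathscr M_u$, and let $\gamma$ be an orientation preserving isometry of $\widetilde\Lambda$ which fixes $u$. The theorem provides a monodromy operator $\gamma_u$ of $H^*(\mathscr M_u)$, inducing $\gamma$ on $H^2(\mathscr M_u)=u^\perp$, such that $\gamma\otimes\gamma_u$ multiplies $v(\mathscr U)$ by the exponential of a class in $H^2(\mathscr M_u)$.

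Let $\gamma$ belong to a sufficiently small arithmetic subgroup of $SO(T)$, and extend it by the identity on $T^\perp$. Then $\gamma$ and $g\gamma g^{-1}$ are integral, and they fix $w$ and $(1,0,1-n)$ respectively.

Apply the theorem to $\mathscr M$ and to $S^{[n]}=\mathscr M_{(1,0,1-n)}$. In the second case we first conjugate $g\gamma g^{-1}$ by the duality involution, to pass from the Mukai pairing to the intersection pairing. We obtain monodromy operators $\gamma_1$ of $S^{[n]}$ and $\gamma_2$ of $\mathscr M$, both inducing $\gamma$ on $T$, such that
$$\gamma_1\circ\phi_0\, g=\phi_0\, g\circ\gamma,\qquad(\gamma\otimes\gamma_2)\,v(\mathscr F)=v(\mathscr F)$$
up to exponentials of classes of degree $2$.

By (3.6), $\gamma_1\otimes\gamma_2$ multiplies $\operatorname{ch}(\mathbb V)$ by such an exponential, so it fixes $\Delta(\mathbb V)$. On a subgroup of finite index, monodromy acts through the integrated LLV representation [Ma1, Sect. 4]. The lemma follows by Borel density. $\square$

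### 3.5. Slope stability

Choose $\beta\in\operatorname{NS}(S)_{\mathbb Q}$ with $\beta\cdot l=(n-2)\nu-e$, and put
$$\omega_\epsilon:=\boldsymbol\mu(h+\epsilon\beta)-\epsilon\delta .$$
By (3.7) this class lies in $T_{\mathbb R}$. It is Kähler for small $\epsilon>0$.

**Lemma 3.5.** *If $\epsilon>0$ is small enough, then $\Phi(F)^\flat$ is $\omega_\epsilon$ slope stable for all $[F]\in\mathscr M$.*

*Proof.* By Fujiki's formula we may measure slopes by
$$\mu_\epsilon:=q(c_1/\operatorname{rk}-b_0,\ \omega_\epsilon).$$
By Lemma 3.3, (3.3) and (3.5), the classes $c_1/\operatorname{rk}-b_0$ of $\mathscr B^\flat$, $\Phi(F)^\flat$ and $\mathscr A^\flat$ are respectively
$$-\frac{\delta}{r(n-1)},\qquad\frac{\boldsymbol\mu(l)-\nu\delta}{r(n\nu+e)},\qquad0 .$$
Therefore
$$\mu_\epsilon(\mathscr B^\flat)=-\frac{2\epsilon}r\ <\ \mu_\epsilon(\Phi(F)^\flat)=-\frac\epsilon r\ <\ \mu_\epsilon(\mathscr A^\flat)=0.\tag{3.8}$$

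External products of slope stable bundles are slope stable [OG1, Prop. 4.4]. Hence $\mathscr A$, $\mathscr B$ and $\mathscr G(\mathscr H)$ are slope stable as equivariant bundles, with equal slopes, for the polarization of $S^n$ induced by $h$. So (3.2) refines to an equivariant Jordan–Hölder filtration of $\Phi F$.

Let $\mathscr S\subset\Phi(F)^\flat$ be a nonzero proper saturated subsheaf. By restriction to the locus of reduced subschemes, it determines a saturated equivariant subsheaf $V\subset\Phi F$. Semistability of $\Phi F$ gives $\mu_0(\mathscr S)\le\mu_0(\Phi(F)^\flat)$, with equality exactly when $V$ has the slope of $\Phi F$.

*Suppose that the inequality is strict.* By rationality, the difference is then at least a positive constant. For a fixed small $\epsilon_1>0$, the slopes $\mu_{\epsilon_1}(\mathscr S)$ are bounded above, uniformly in $\mathscr S$ and $F$. Since $\mu_\epsilon$ is affine in $\epsilon$, such an $\mathscr S$ does not destabilize when $\epsilon$ is small.

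*Suppose that equality holds.* Take an equivariant Jordan–Hölder filtration of $\Phi F$ which passes through $V$. The double duals of its factors are the bundles in (3.2). Comparing Hilbert polynomials shows that the factors equal their double duals. So $V$ is a subbundle, and $\mathscr S=V^\flat$.

The factor $\mathscr G(\mathscr H)$ occurs only once. Hence one of $V$ and $\Phi F/V$ is an iterated extension of copies of $\mathscr A$ and $\mathscr B$. This extension splits, because $\mathscr E^{\boxtimes n}$ is rigid. By Lemma 3.2, either $V$ is a sum of copies of $\mathscr B$, or $\Phi F/V$ is a sum of copies of $\mathscr A$. In both cases (3.8) shows that $\mathscr S$ does not destabilize. $\square$

### 3.6. Proof of Proposition 3.1

Item (1) is Lemma 3.2, and the first half of Item (2) is Lemma 3.4. By Lemma 3.4 and Schur's Lemma, the Donaldson–Mukai map $\lambda$ restricts to a multiple of the identity of $T$.

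Let $\epsilon>0$ be small and rational. By Lemmas 3.2 and 3.5, $\mathscr M$ maps injectively to the moduli space of $\omega_\epsilon$ slope stable bundles. By [OG1, Prop. 6.5], the Donaldson–Mukai image of the polarization is ample on every projective subscheme of that moduli space. So $\lambda(\omega_\epsilon)$ is ample, and in particular $\lambda|_T\ne0$. We fix the sign of the embedding $T\to H^2(\mathscr M;\mathbb Q)$ so that the multiple is positive. This proves Item (2).

By convexity, $\omega_\epsilon$ is Kähler on both factors for every small real $\epsilon>0$. Take $\epsilon$ irrational, and let $\omega_0$ be the resulting class. The rational $(1,1)$-classes of $T$ form the nondegenerate plane spanned by $\boldsymbol\mu(h)$ and $\boldsymbol\mu(\beta)-\delta$. Item (3) follows.

For Item (4), let $\mathscr S\subset\mathbb V$ be a nonzero subsheaf of smaller rank. For the class $(\omega_0,\tau\omega_0)$, the difference between the slopes of $\mathscr S$ and $\mathbb V$ is, up to a positive factor, of the form $x_1+x_2/\tau$. Here $x_1$ is the difference of the slopes on a general fiber $S^{[n]}\times\{y\}$.

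By the proof of Lemma 3.5, $x_1$ is bounded above by a negative constant. The sum $x_1+x_2$ is bounded above, because it is the difference of the slopes for $\tau=1$. So $x_1+x_2/\tau<0$ for $\tau\gg0$. $\square$

## 4. Proofs of the main results

### 4.1. Twistor deformations inside $T$

We recall Verbitsky's results [Ve1, Thm. 11.1, Cor. 8.1]. See [Pe] for twisted bundles, and [Ma3, Sect. 5] for the use of these results on products. Consider a compact manifold with a hyperkähler metric.

- A slope stable twisted vector bundle with $SU(2)$-invariant discriminant is projectively hyperholomorphic. It extends to a slope stable twisted bundle on every twistor fiber.
- A hyperholomorphic bundle is polystable on every twistor fiber, and the dimensions of its cohomology groups do not depend on the fiber.

Keep the notation of Section 3. Let $\mathfrak M_1$ and $\mathfrak M_2$ be the connected components of the moduli spaces of marked HK manifolds which contain $S^{[n]}$ and $\mathscr M$. The markings identify $T$ with a hyperplane in the second rational cohomology of every member of $\mathfrak M_1$ or $\mathfrak M_2$.

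We call a subspace of $T_{\mathbb R}$ *generic* if no nonzero vector of $T$ is orthogonal to it.

**Proposition 4.1.** *Let $Y$ belong to $\mathfrak M_1$ or to $\mathfrak M_2$, and let $\omega$ be a Kähler class on $Y$. Suppose that $\operatorname{Re}\sigma_Y$, $\operatorname{Im}\sigma_Y$ and $\omega$ span a generic subspace $\Pi\subset T_{\mathbb R}$. Then $Y$ is the corresponding member of a pair $(X,W)\in\mathfrak M_1\times\mathfrak M_2$ such that $W$ is an isometric moduli space on $X$, with the given $\omega$ and $T$. The universal bundle is a deformation of $\mathbb P(\mathbb V)$.*

*Proof.* Let $\Pi_0$ be the positive $3$-plane spanned by $\omega_0$ and by the real and imaginary parts of the symplectic form of $S^{[n]}$. It is generic by Proposition 3.1.

**A chain of twistor lines.** There is a chain of positive $3$-planes in $T_{\mathbb R}$ from $\Pi_0$ to $\Pi$, in which consecutive members share a generic $2$-plane. The argument is that of [Hu, Prop. 3.7], and we recall it.

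A generic $3$-plane contains a generic $2$-plane, and generic positive $2$-planes are dense in the connected space of all positive $2$-planes. Two nearby ones, $\langle a,b\rangle$ and $\langle a',b'\rangle$, are joined by the $3$-planes
$$\langle a,b,c\rangle,\qquad\langle a,b',c\rangle,\qquad\langle a',b',c\rangle.$$
Here $c$ is chosen so that these are positive and $\mathbb Rc$ is generic.

**Deforming the bundle.** Give $S^{[n]}\times\mathscr M$ the product hyperkähler metric with Kähler class $(\omega_0,\tau\omega_0)$. The algebra $\mathfrak{su}(2)$ acts on cohomology through $\mathfrak{so}(\Pi_0)\subset\mathfrak{so}(T_{\mathbb R})$. By Proposition 3.1, $\mathbb V$ is projectively hyperholomorphic. We move along the twistor line to the period shared with the next $3$-plane.

At this period, the rational Néron–Severi group of each factor is the line $T^\perp$. On the initial factor this line is orthogonal to a Kähler class, so it is not spanned by a wall divisor. Wall divisors are deformation invariant, and they cut out the Kähler cone inside the positive cone [Mo, AV]. Hence at this period the Kähler cone of each factor is the whole positive cone.

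The next $3$-plane therefore defines a Kähler class on both factors. All line bundles on the product have degree zero for both the old and the new Kähler class. So the deformed twisted bundle is still stable, and its discriminant is invariant under the new $\mathfrak{su}(2)$. We can thus continue along the chain.

On the last twistor line we reach a pair $(X,W)$ with period $\sigma_Y$ and Kähler class $\omega$. By the Global Torelli Theorem ([Ve2], [Ma2, Thm. 1.3]), the appropriate member of this pair is $Y$. Let $\mathbb V'$ be the resulting twisted bundle on $X\times W$.

**Identifying the component.** Along each twistor line, the bundles $\mathscr Hom(\mathbb V_y,\mathbb V_{y'})$ are hyperholomorphic. Hence Item (1) of Proposition 3.1 also holds for $\mathbb V'$.

The restrictions $\mathbb V'_y$ are projectively hyperholomorphic, hence polystable. They are also simple, so they are $\omega$ slope stable. Their projectivizations are pairwise non-isomorphic, because $\operatorname{Pic}(X)$ is torsion free.

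We obtain an injective holomorphic map $W\to M(X,\omega)$. At every point of its image, the Zariski tangent space has dimension $2m=\dim W$. So $M(X,\omega)$ is smooth at these points, and the map is an open embedding. Since $W$ is compact, the image is a connected component.

Item (2) of Definition 1.1 follows from Item (2) of Proposition 3.1 by parallel transport. $\square$

### 4.2. The proof of Theorem 1.2

Let $e:=2(n-1)t-n$, so that $e\ge m$. Let $L$ be the lattice with basis $w,s,p$ and
$$w^2=2m-2,\quad s^2=-2,\quad p^2=0,\quad\langle w,s\rangle=e,\quad\langle w,p\rangle=\langle s,p\rangle=r .$$
Embed it primitively in $\widetilde\Lambda$.

In $L$, the quotient $p^\perp/p$ is generated by $w-s$, which has square $2m-4-2e\le-4$. So $L$ has signature $(1,2)$, and (A1) holds.

Since $\langle L,p\rangle=r\mathbb Z$, a decomposition of $w$ or $s$ into positive classes has exactly one summand different from $p$. For $i\geq1$, both $(w-ip)^2$ and $(s-ip)^2$ are less than $-2$, because $r>m$. Hence the triple is admissible.

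Here $\nu=1$, so $\mathbb V$ has rank $r^n(n+e)=2(n-1)t\,r^n$. The class $l$ of (3.3) is the image of $w-s$ in $H^2(S;\mathbb Z)$, and it is primitive. By (3.7), $T$ is the orthogonal of
$$\xi_0:=\boldsymbol\mu(l)+(t-1)\delta .$$
This class has divisibility $1$, and
$$q(\xi_0)=2m-4-2e-2(n-1)(t-1)^2=2(m-1)-2(n-1)t^2.$$

By Eichler's criterion and the description of the monodromy group in [Ma2, Sect. 9], there is a parallel transport operator which takes $\xi_0$ to $\xi$. The hypothesis on $\omega$ says that the associated $3$-plane is a generic subspace of $T_{\mathbb R}$. The theorem now follows from Proposition 4.1. $\square$

### 4.3. The proof of Theorem 1.3

For a Kähler class $\omega$ on $W$, let $N(\omega)\subset\widetilde\Lambda$ be the lattice of classes orthogonal to $\sigma_W$ and $\omega$. It contains $w$, and it has signature $(1,\operatorname{rk}N(\omega)-1)$.

If $q_W(\omega,\cdot)$ takes rational values on $\operatorname{NS}(W)$, then
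$$\operatorname{rk}N(\omega)\ge\rho(W).\tag{4.1}$$
Such Kähler classes are dense among all Kähler classes. They are also dense among those orthogonal to a given integral class of type $(1,1)$.

Suppose that $(*)$ holds.

In Case (a), choose $\omega$ orthogonal to $v$ and satisfying (4.1). Apply Proposition 2.2 to $N_0=N(\omega)$.

In Case (b), let $N$ be the saturation of $\mathbb Zv+\mathbb Zw$. By [BM, Thm. 12.1] and [BHT, Mo], no Kähler class is orthogonal to a nonzero $(1,1)$-class $u\in\widetilde\Lambda$ with $u^2\ge-2$ and $0\le\langle u,w\rangle\le w^2/2$. So (2.3) holds, and Proposition 2.3 applies.

In both cases we obtain an admissible triple $(w,s,p)$ such that $T_{\mathbb C}$ contains $\sigma_W$ and a Kähler class of $W$. After perturbing this class inside $T_{\mathbb R}\cap H^{1,1}(W)$, we may assume that the associated $3$-plane is generic.

The isometry $H^2(\mathscr M;\mathbb Z)\cong w^\perp=H^2(W;\mathbb Z)$ is compatible with the embeddings in $\widetilde\Lambda$. By [Ma2, Thm. 9.8], either it or its negative is a parallel transport operator. So Proposition 4.1 applies to $Y=W$.

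Conversely, let $W$ be an isometric moduli space on $X$, with $T$ and $\omega$ as in Definition 1.1. The quadratic spaces $H^2(X;\mathbb Q)\oplus\langle2n-2\rangle$ and $\widetilde\Lambda_{\mathbb Q}$ are isometric. By Witt's Theorem, the isometric embedding $T\to H^2(W;\mathbb Q)$ extends to an isometry between them.

We obtain a rational vector of square $2n-2$ which is orthogonal to $\sigma_W$ and to the Kähler class $\lambda(\omega)$. Write it as $(a/c)v$, with $v$ primitive and $a,c$ coprime positive integers. Then $a^2v^2=2(n-1)c^2$. As $v^2$ is even, $a^2$ divides $n-1$. If $n-1$ is squarefree then $a=1$, and $(*)$ holds. $\square$

### 4.4. The proof of Corollary 1.4

It suffices to verify $(*)$. Choose a Kähler class $\omega$ satisfying (4.1).

Suppose that $\rho(W)\ge4$ and that $n-1$ is squarefree. By Meyer's Theorem, $N(\omega)\otimes\mathbb Q$ represents $2n-2$. Then $(*)$ follows as at the end of Subsection 4.3.

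Suppose that $\rho(W)\ge5$. The space $(w^\perp\cap N(\omega))\otimes\mathbb Q$ is negative definite of dimension at least $4$, so it represents every negative rational number. Let $k$ be a large integer prime to $n-1$, and choose $\zeta$ in this space with $\zeta^2=2n-2-k^2/w^2$. The vector
$$\frac{k}{w^2}\,w+\zeta$$
has square $2n-2$, and its pairing with $w$ is $k$. Write it as $(a/c)v$, with $v$ primitive and $a,c$ coprime positive integers. Then $a$ divides $k$ and $a^2$ divides $n-1$. Hence $a=1$, and $(*)$ holds. $\square$
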